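\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\Poiss}{\operatorname{Poisson}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Th]{Definition}

\title[Free words in random permutations are asymptotically uniform]{Free words in several independent random permutations are asymptotically uniform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $w$ be a nontrivial free word which is not a proper power, and let $\sigma_n$ be its value at independent uniform permutations of $\{1,\ldots,n\}$. We prove that the law of $\sigma_n$ is within total variation distance $O(n^{-\beta})$, for some $\beta>0$, of the uniform law on the symmetric group or on the alternating group, according to the parity of $w$. The estimate is local: every permutation of possible sign with at most $n^\beta$ cycles has asymptotically its uniform probability. We also treat letters which are uniform in conjugacy classes, or whose cycle lengths are restricted to arbitrary sets $A_1,\ldots,A_k$. Under a nondegeneracy condition on $w$, the permutation $\sigma_n$ is then asymptotically uniform given its sign and its cycles of bounded length, and given its sign alone if the $A_i$ are infinite. In particular the long cycles have a Poisson--Dirichlet limit, which answers a question of Benaych-Georges.
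\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}
Fix an element $w$ of the free group $F_k$ on $g_1,\ldots,g_k$. Let $s_1,\ldots,s_k$ be independent random permutations of $\{1,\ldots,n\}$, put $\sigma_n=w(s_1,\ldots,s_k)$, and let $N_l(\sigma_n)$ be the number of its cycles of length $l$. Nica \cite{Ni} proved that if the $s_i$ are uniform and $w\ne1$ is not a proper power, then for fixed $l$ the law of $N_l(\sigma_n)$ tends to $\Poiss(1/l)$, as it does for a uniform permutation.

Benaych-Georges \cite{BG} obtained the joint convergence of $N_1(\sigma_n),\ldots,N_l(\sigma_n)$ to independent Poisson variables. He also allowed $s_i$ to be uniform among the permutations with all cycle lengths in a set $A_i$, assuming that
\begin{equation}\label{tech}
A_i\text{ is finite}\qquad\text{or}\qquad\textstyle\sum_{j\notin A_i}1/j<\infty .
\end{equation}
His theorems cover the cyclically reduced non-power words of length at least two when all $A_i$ are infinite, and the word $g_1\cdots g_k$ otherwise, products of two involutions being exceptional. He asked whether there is a limit theorem for the whole partition into cycles, and suggested the Poisson--Dirichlet law.

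Cycles of bounded length have since been studied in depth. See \cite{LP,PP,HP,Ca} for uniform letters and the expectations of stable characters, \cite{KM} for conjugation invariant letters, and \cite{PZ} for random actions of free products. Less is known about the whole law of $\sigma_n$; see \cite{La} for the general problem. Convergence to the uniform law in total variation was proved, using character formulas, for the commutator \cite{GS}, for $g_1^ag_2^b$ \cite{LS}, for products of two words in disjoint sets of letters \cite{LST}, and for certain products of two conjugacy classes \cite{Ga,CP}. For general words, Alekseev, Schneider and Thom \cite{AST} proved convergence in the transport distance associated with the normalized Hamming metric, and Shomroni \cite{Sh} extended this to tuples of words. That distance does not see the lengths of the long cycles, since one transposition can cut a cycle in half.

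In this paper we prove convergence in total variation for all non-power words.

\subsection{Words in uniform permutations}
Let the $s_i$ be uniform and let $w\neq1$ not be a proper power. Put $G_n=\Al_n$ if every generator has even exponent sum in $w$, and $G_n=\Sy_n$ otherwise. Theorem \ref{thU} gives $\beta=\beta(w)>0$ such that
\[
\Prob(\sigma_n=\pi)=\frac{1+O(n^{-\beta})}{|G_n|}\qquad\text{for every $\pi\in G_n$ with at most $n^\beta$ cycles.}
\]
Consequently
\[
\dtv\big(\sigma_n,\mathrm{Unif}(G_n)\big)=O(n^{-\beta}).
\]
The same holds with $G_n=\Al_n$ when the $s_i$ are uniform in $\Al_n$. For proper powers the conclusion is false, already for the number of fixed points \cite{Ni}. So the words that are almost uniform on alternating groups are exactly the nontrivial non-powers.

Every limit theorem in distribution for a uniform element of $G_n$ therefore holds for $\sigma_n$. The local estimate also reaches rare events. For instance, when $G_n=\Sy_n$, the probability that $\sigma_n$ is an $n$-cycle is equivalent to $1/n$. It implies too that every permutation agrees with a value of $w$ outside a bounded number of points (Corollary \ref{image}). The bound of Schneider and Thom \cite{ST}, which also covers powers, is $O(n^{1-\varepsilon})$ points.

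\subsection{Conjugacy classes and restricted cycle lengths}
For other laws of the letters, the cycles of bounded length need not behave as in a uniform permutation \cite{BG,PZ}. We show that they are the only obstruction. Let $\sigma_n^{[l]}$ be obtained from $\sigma_n$ by resampling it uniformly among the permutations with the same sign and the same $N_1,\ldots,N_l$. If the $s_i$ are uniform in conjugacy classes which are generic for $w$ (Definition \ref{generic}), Theorem \ref{thC} gives a constant $l_0$ with
\[
\dtv\big(\sigma_n,\sigma_n^{[l_0]}\big)=O(n^{-\beta}).
\]
Theorem \ref{thA} applies this to the model of \cite{BG}, without the assumption \eqref{tech}.
\begin{itemize}
\item[-] If all $A_i$ are infinite, then for every word treated in \cite{BG} one can take $l_0=0$. Thus $\sigma_n$ is asymptotically uniform given its sign.
\item[-] In general, put $d_i=\sup A_i$. The estimate holds for every word involving at least two letters which is cyclically reduced modulo the relations $g_i^{d_i}=1$ and which, modulo these relations, is neither a proper power nor conjugate to its inverse.
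\end{itemize}
In all these cases the long cycles have the Poisson--Dirichlet limit $\mathrm{PD}(1)$.

\subsection{Comments on these results and open questions}
a) The proof uses no characters. We compare the probabilities of two cycle types by changing a few values of one letter. Such a change multiplies $\sigma_n$ by several transpositions at correlated places, and the main task is to show that these places are nearly independent relative to the cycles of $\sigma_n$. For this we cut the cycles into arcs of length $n^{1-a}$, with $a>0$ small. A bounded number of arcs can be explored while revealing only a small part of the letters, and there are only polynomially many choices of them, so a union bound handles all arcs at once. We then keep the changes in which all transpositions but two have no effect on the cycle type.

Several tools are classical. Exposing permutations along a word goes back to Broder and Shamir \cite{BS}. Counting by switchings is described in \cite{Wo}. Split--merge moves are used to identify Poisson--Dirichlet laws in \cite{DMZZ,Sc}. Lemma \ref{shortU} is a quantitative form of the method of \cite{Ni,LP,BG}, and Lemma \ref{shortC} follows the Stein--Chen method \cite{BHJ}.

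b) Our exponent $\beta$ is small, and we do not know the best one. The conjecture that a non-power word takes every value in $\Al_n$ for large $n$ (see \cite{AST}) is not settled here: we miss some permutations with many short cycles. When some $A_i$ are finite, we do not treat words that are conjugate to their inverse, or that are not reduced, modulo the relations $g_i^{d_i}=1$.

\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$, $(x)_r=x(x-1)\cdots(x-r+1)$, $\fix$ for the number of fixed points, and $|w|$ for the length of $w$. The set $\Sy_n(A)$ consists of the permutations with all cycle lengths in $A$. Constants $C$ and implied constants depend only on $w$ and on the parameters $\delta,\gamma$ below, and in Section \ref{secA} also on the $A_i$. The integer $n$ is always large.

\section{Combinatorial preliminaries: following a word along its cycles}

\subsection{Mixed words and generic classes}
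A word is \emph{mixed} if it has the form
\[
w=g_{i_L}^{\alpha_L}\cdots g_{i_1}^{\alpha_1},\qquad L\ge2,\qquad \alpha_q\ne0\ \text{ and }\ i_q\neq i_{q+1}\ \text{ for all }q\in\Z/L .
\]
Every word is conjugate to a mixed word or to a power of a generator.

\begin{defi}\label{generic}
Let $w$ be mixed, $0<\delta\le1/2$ and $c=(c_1,\ldots,c_k)\in\Sy_n^k$. Put $D_i=\{a\in\Z:\fix(c_i^a)>n^{1-\delta}\}$. We call $c$ \emph{$\delta$-generic} for $w$ if:
\begin{itemize}
\item[(H0)] $\alpha_q\notin D_{i_q}$ for all $q$;
\item[(H1)] there is no $h\ne0$ in $\Z/L$ with $i_{q+h}=i_q$ and $\alpha_{q+h}-\alpha_q\in D_{i_q}$ for all $q$;
\item[(H2)] there is no $h\in\Z/L$ with $i_{h-q}=i_q$ and $\alpha_{h-q}+\alpha_q\in D_{i_q}$ for all $q$.
\end{itemize}
\end{defi}

Until the end of Section \ref{seckey}, $w$ is mixed and $c$ is $\delta$-generic. We put $s_i=\phi_i^{-1}c_i\phi_i$, where $\phi=(\phi_1,\ldots,\phi_k)$ is uniform in $\Sy_n^k$, and $\sigma=w(s_1,\ldots,s_k)$. All estimates are uniform in $c$.

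\subsection{Ports, states and switchings}
For $x\in[n]$ and each color $i\in[k]$, introduce two \emph{ports} $(x,i)^{\rm out}$ and $(x,i)^{\rm in}$. An \emph{edge} joins $(x,i)^{\rm out}$ to $(\phi_i(x),i)^{\rm in}$.

A \emph{state} is a pair $(x,p)\in[n]\times\Z/2L$, and $p$ is its \emph{phase}. Each state has two ports, an entrance and an exit, which do not depend on $\phi$:
\[
\begin{array}{lll}
(x,2q-1):&\text{entrance }(x,i_{q-1})^{\rm out},&\text{exit }(x,i_q)^{\rm out};\\[2pt]
(x,2q):&\text{entrance }(x,i_q)^{\rm in},&\text{exit }(c_{i_q}^{\alpha_q}(x),i_q)^{\rm in}.
\end{array}
\]
Let $T\xi$ be the state of the next phase whose entrance is joined by an edge to the exit of $\xi$. Then $T$ permutes the states and $T^{2L}(x,1)=(\sigma(x),1)$. We identify a cycle of $\sigma$ of length $l$ with the corresponding cycle of $T$, which has $2Ll$ states.

Two ports are \emph{adjacent} if they are the two ports of a state. The \emph{distance} between ports is the graph distance for this relation, so it does not involve the edges. A ball of radius $r\ge1$ has $O(r)$ ports, and each port belongs to $O(1)$ states.

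A port $(x,i)^{\rm in}$ is \emph{defective} if $c_i^a(x)=x$ for some $a\notin D_i$ with $|a|\le2|w|$. There are $O(n^{1-\delta})$ defective ports, and a port adjacent to a defective one is defective. A state is defective if its ports are. By (H0), the two ports of a nondefective state are distinct.

\begin{lem}\label{sep}
Let $\xi_1,\ldots,\xi_{2L}$ and $\zeta_1,\ldots,\zeta_{2L}$ be sequences of nondefective states, each with consecutive phases.

(a) If $\zeta_t$ has the same entrance and the same exit as $\xi_t$ for all $t$, then $\zeta_t=\xi_t$ for all $t$.

(b) It is impossible that, for all $t$, the entrance and exit of $\zeta_{2L+1-t}$ are respectively the exit and entrance of $\xi_t$.
\end{lem}

\begin{proof}
In (a) the phases differ by an even constant $2h$. The state $\xi_t=(x,2q)$ shows that $i_{q+h}=i_q$ and that $c_{i_q}^{\alpha_{q+h}-\alpha_q}$ fixes $x$. Hence $\alpha_{q+h}-\alpha_q\in D_{i_q}$. Every $q$ occurs, so $h=0$ by (H1), and a state is determined by its phase and its entrance. In (b) the corresponding phases have an even constant sum $2h$, and the same argument contradicts (H2).
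\end{proof}

Let $e(x)$ be the edge at $(x,i_1)^{\rm out}$. Let $p_1=1,p_2,\ldots,p_m$ be the phases whose exits have color $i_1$. We have $m\ge2$, and $2L$ is not one of these phases. Let $\xi_j(x)$ be the state of phase $p_j$ whose exit is an end of $e(x)$. Thus $\xi_1(x)=(x,1)$, and each $\xi_j$ is a bijection from $[n]$ to the states of phase $p_j$.

For $x\neq y$, the \emph{switching} at $\{x,y\}$ replaces $\phi_{i_1}$ by $\phi_{i_1}\circ(x\,y)$. It is an involution on $\Sy_n^k$. It leaves the pairs $\{\xi_j(x),\xi_j(y)\}$ unchanged, as well as the states $\xi_j(z)$ for $z\ne x,y$. It replaces $T$ by
\begin{equation}\label{switch}
T\circ\prod_{j=1}^m\big(\xi_j(x)\ \xi_j(y)\big).
\end{equation}

\subsection{Explorations}
An \emph{exploration} is a succession of walks which reveal edges as they need them. A port is \emph{free} as long as its edge has not been revealed.

A walk begins with a \emph{draw} of a uniform state of phase $1$, independent of everything else; this draw is called a \emph{start}. The walk then follows $T$. Whenever it has to leave a state by a free exit, a new draw reveals the other end of the edge. The walk is stopped by a rule depending on the past, and at the latest when it comes to a state visited before.

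The draws are numbered by \emph{times} $\tau=1,2,\ldots$. The states visited from draw $\tau$ until the next draw form the \emph{run} $\tau$. We write $h_\tau$ for the entrance of its first state (the \emph{drawn port}) and $h^+_\tau$ for the exit of its last state. If $\tau$ is not a start, it reveals the edge $\{h^+_{\tau-1},h_\tau\}$, and given the past $h_\tau$ is uniform among the free ports of the appropriate kind. There will always be fewer than $n/2$ draws. So for distinct times $\tau_a$ and any ports $f_a$,
\begin{equation}\label{draw}
\Prob(h_{\tau_1}=f_1,\ldots,h_{\tau_u}=f_u)\le(2/n)^u .
\end{equation}

Fix $0<\gamma\le\delta/20$ and put
\[
H=\lfloor n^\gamma\rfloor,\qquad \Lambda=H^2,\qquad W=H^4 .
\]
Two distinct times \emph{collide} if their drawn ports are at distance at most $W$. A time $\tau$ is \emph{irregular} if it is a start, if $h_\tau$ is defective, or if it collides with an earlier time. Otherwise it is \emph{regular}. A time is \emph{special} if it is irregular or collides with a later time.

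Link two special times if they collide or differ by at most $W$, and call the connected components \emph{clusters}. The exploration is \emph{sparse} if every cluster has fewer than $H$ elements. An initial part of a sparse exploration is sparse.

\begin{lem}\label{sparse}
An exploration with at most $\sqrt H$ walks and at most $Z\le nH^{-20}$ draws is sparse with probability at least $1-e^{-H}$.
\end{lem}

\begin{proof}
Suppose that a cluster has at least $H$ elements. We build a subset $S$ of it in $u=\lfloor H/2\rfloor$ steps, starting from $\emptyset$. If a time outside $S$ collides with an element of $S$, we add it. Otherwise the cluster contains a time $\tau\notin S$ within $W$ of $S$; at the first step we take any $\tau$ in the cluster. If $\tau$ collides with some $\tau'$, we add both. If not, $h_\tau$ is defective or $\tau$ is a start, and we add $\tau$.

Sum \eqref{draw} over the possible times and ports. The four kinds of steps contribute factors at most
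\[
CHWZ/n,\qquad CHW^2Z/n,\qquad CHWn^{-\delta},\qquad CHW,
\]
with an extra factor $n$ for the first step. The first three are $O(H^{-11})$, and the fourth kind occurs at most $\sqrt H$ times. The total is at most $n\,2^u(CH^5)^{\sqrt H}(CH^{-11})^{u-\sqrt H}\le e^{-H}$.
\end{proof}

At a given moment, a \emph{string} is a sequence $\zeta,T\zeta,T^2\zeta,\ldots$ of distinct unvisited states joined by revealed edges. The next lemma is deterministic.

\begin{lem}\label{struct}
At any moment of a sparse exploration, the following hold.

(a) If $\tau$ is regular, run $\tau$ consists of one state, whose exit is free at that time.

(b) Every run and every string has at most $\Lambda$ states.

(c) If the walk started at time $\tau_0$ returns to its first state during run $\tau$, then $\tau$ belongs to the cluster of $\tau_0$.
\end{lem}

\begin{proof}
Let $\mc H_\tau$ be the graph on the ports obtained by adding to the adjacency relation the links $h_{\tau'}\sim h_{\tau'+1}$ for $\tau'<\tau$. For a cluster $K$, the \emph{$K$-depth} of a port at time $\tau$ is its distance in $\mc H_\tau$ to $\{h_{\tau'}:\tau'\in K,\ \tau'\le\tau\}$. A port of depth $d$ is within distance $d$ of an already drawn port. Moreover,
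\begin{equation}\label{apart}
\text{no port has depth at most $W/2$ for two different clusters.}
\end{equation}
Indeed, along a path of length at most $W$ in $\mc H_\tau$, one passes from one time to another by a link or by a collision. So successive special times on the path belong to the same cluster.

For a revealed edge $\{h^+_{\tau-1},h_\tau\}$, say that $\tau-1$ \emph{owns} the first port and $\tau$ owns the second. We prove (a) by induction on $\tau$, together with:
\begin{itemize}
\item[$(*)$] if $\tau$ is the $j$th element of a cluster $K$, then run $\tau$ has at most $\Lambda$ states, and their ports have $K$-depth at most $4j\Lambda$.
\end{itemize}
Assume this for the times before $\tau$. All ports met before time $\tau$ are then within distance $4H\Lambda<W/2$ of earlier drawn ports. If $\tau$ is regular, the exit of the state entered through $h_\tau$ is not one of them and differs from $h_\tau$, so it is free. This gives (a), and $(*)$ for regular $\tau$.

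To go on, consider distinct states $\zeta_1,\ldots,\zeta_r$, consecutive along revealed edges, none of which is the state of a nonspecial run. We make three observations.

(i) \emph{Among any $2L$ consecutive states of $\zeta_2,\ldots,\zeta_{r-1}$, one has a port with a special owner.} Otherwise, consider one of these $2L$ states. The owners of its ports are nonspecial and their drawn ports are within distance $3$, so they are the same time $\tau'$. The state is therefore nondefective, and its ports are $h_{\tau'}$ and $h^+_{\tau'}$. So the $2L$ states follow the states of $2L$ consecutive nonspecial runs, either forwards or backwards. This contradicts Lemma \ref{sep}.

(ii) \emph{Let $1\le d\le4H\Lambda$ bound the $K$-depth of a port of $\zeta_1$ and of all ports owned by elements of $K$. Then for $t\le\Lambda$ the ports of $\zeta_t$ have $K$-depth at most $d+3t$.} Passing through a state changes the depth by at most $1$. Crossing an edge $\{h^+_{\tau'-1},h_{\tau'}\}$ changes it by at most $2$ if $\tau'-1$ is not special. If $\tau'-1$ is special, it belongs to $K$ by $(*)$ and \eqref{apart}, and both ends of the edge have depth at most $d$. This argument applies to any sequence of states consecutive along revealed edges.

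(iii) \emph{Under the assumption of (ii), $r=O(H)$.} By (ii), $(*)$ and \eqref{apart}, every special owner met in the first $\Lambda$ states belongs to $K$. The elements of $K$ own at most $2H$ ports, which belong to $O(H)$ states. Now (i) gives $\min(r,\Lambda)=O(H)$.

Let $\tau$ be the $j$th element of $K$. The states of run $\tau$, except perhaps the last, are distinct and were not visited before. So (ii) and (iii), with $d=4(j-1)\Lambda+1$, prove $(*)$ and complete the induction.

For a string with more than $2L+1$ states, (i) gives a port with a special owner among the first $2L+1$ states. Applying (iii) from there proves (b). In (c), the time $\tau$ is irregular by (a), and $h_{\tau_0}$ is a port of run $\tau$. We conclude by $(*)$ and \eqref{apart}.
\end{proof}

\begin{lem}\label{few}
For $0<\gamma'\le\delta$, with probability at least $1-\exp(-n^{\gamma'/50})$, the permutation $\sigma$ has at most $n^{\gamma'}$ cycles longer than $n^{\gamma'}$.
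\end{lem}

\begin{proof}
In this proof take $\gamma=\gamma'/23$ and $r=\lfloor\sqrt H\rfloor$. At most $H^{22}$ cycles are longer than $nH^{-22}$. For $H^{10}\le l\le nH^{-22}$, let $X$ count the cycles with length in $(l,2l]$. Explore $r$ walks of at most $4Ll$ steps each, so that there are at most $Z=O(rl)$ draws. Let $\mc E$ be the event that the starts lie in $r$ different cycles counted by $X$. Then $\Prob(\mc E)\ge(l/n)^r\,\E (X)_r$.

Suppose that $\mc E$ holds and that the exploration is sparse. By Lemma \ref{struct}(b), each walk contains more than $H^8$ draws. By Lemma \ref{struct}(c), all the starts and the last time belong to one cluster. Cut this cluster into blocks at its gaps larger than $W$. Each block spans at most $HW$ times, so there are $u+1$ blocks with $r\le u<H$.

Order the blocks so that the first contains time $1$ and each later block contains a time $\tau_a$ colliding with a time $\tau_a'$ of a previous block. There are at most $Z$ choices for $\tau_a$. There are $O(H^2W)$ choices for $\tau'_a$, which is within $HW$ of $1$ or of a previous $\tau_{a'}$. These $u$ collisions form a forest, so by \eqref{draw} they have probability at most $(CW/n)^u$. Therefore
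\[
\Prob(\mc E)\le e^{-H}+\sum_{u\ge r}(CZH^{10}/n)^u .
\]
This gives $\E(X)_r\le2H^{11r}$, and so $\Prob(X\ge H^{13})\le H^{-r}$. Summing over $O(\log n)$ dyadic values of $l$, we find at most $H^{23}$ cycles longer than $H^{10}$, with the required probability.
\end{proof}

\subsection{Arcs and cells}
We now fix the remaining parameters:
\[
R=\lfloor\sqrt H\rfloor,\quad \eps=H^{-2m-30},\quad \eta=H^7\eps,\quad B=\eps^{-6m},\quad b=2B,\quad E=B\lfloor\eps n/B\rfloor .
\]
From now on $\gamma$ is small enough that $b^{100}\le n^\delta$. A cycle is \emph{short} if its length is at most $b$, and \emph{long} otherwise.

The \emph{arc} of length $u$ starting at $z$ is the set $\{T^t(z,1):0\le t<2Lu\}$, provided that these states are distinct. Given arcs $I_1,\ldots,I_u$, a \emph{target} is a set of the form
\[
Y=\{\xi_j(x):\ \xi_a(x)\in I_{f(a)}\text{ for all }a\in A\},
\]
where $j\in[m]$, $\emptyset\ne A\subset[m]$ and $f:A\to[u]$. The last state of an arc has phase $2L$, so it is never a $\xi_a(x)$. Hence $Y$ is known once $I_1,\ldots,I_u$ have been explored. Let $Y^\circ$ consist of the elements of $Y$ which are outside $I_1\cup\cdots\cup I_u$ and lie on a cycle of $T$ with more than $\Lambda$ states.

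\begin{lem}\label{good}
With probability at least $1-e^{-H/2}$, the tuple $\phi$ is \emph{good}, meaning that the following hold.

(G1) For every arc $I$ of length $E$, there are at most $\eta\eps n$ points $x$ such that $I$ contains two of $\xi_1(x),\ldots,\xi_m(x)$.

(G2) Let $I_1,\ldots,I_u$, with $u\le2m$, be arcs of length $E$, and let $J$ be an arc of length $B$, all disjoint. For every target $Y$,
\[
|J\cap Y|/B\ge(1-\eta)|Y^\circ|/n-H^3B^{-1/2}.
\]

(G3) Let $J'$ be a further disjoint arc of length $B$, and let $J,J'$ start at $z,z'$. For all targets $Y,Y'$ of phase $1$, the proportion of $t\in[0,B)$ with $(\sigma^tz,1)\in Y$ and $(\sigma^tz',1)\in Y'$ is at least
\[
(1-\eta)^2|Y^\circ||Y'^\circ|/n^2-2H^3B^{-1/2}.
\]
\end{lem}

\begin{proof}
We explore the arcs from uniform starts, in the order listed, and abandon if a state is visited twice. Each choice of starting points has probability at least $n^{-2m-2}$, independently of $\phi$. So it suffices to bound by $O(\Lambda e^{-H})$ the probability that the walks form disjoint arcs which violate the statement. By Lemma \ref{sparse} we may discard the nonsparse explorations. There are $O(\eps n)$ draws, so a draw which is not a start is irregular with conditional probability $O(W\eps)$.

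(G1) If $I$ contains two of the $\xi_j(x)$, the walk crosses $e(x)$ twice. By Lemma \ref{struct}(a), the second crossing is inside an irregular run. By Chernoff's bound there are $O(W\eps^2n)$ irregular runs, except with probability $e^{-H}$. Each has at most $\Lambda$ states.

(G2), (G3) For $0\le t<B$, let $J(t)$ be the state of $J$ which has the phase of $Y$ and lies in the $t$th period of $2L$ states. We show that for every $S\subset[0,B)$ known before $J$ is explored,
\begin{equation}\label{sample}
|\{t\in S:J(t)\in Y\}|\ge(1-\eta)|S||Y^\circ|/n-H^3\sqrt B,
\end{equation}
except with probability $O(\Lambda e^{-H})$. The same proof applies to $J'$. Taking $S=[0,B)$ gives (G2). Applying the estimate again to $J'$, with $S=\{t:J(t)\in Y\}$, gives (G3).

Fix $t\ge3\Lambda$, and let $J(t)$ be the $v$th state of the walk. Consider the moment at which the run containing the $(v-2\Lambda)$th state ends, and suppose that the exploration is sparse so far. The walk is then at a free exit, at its $v'$th state, with $v-2\Lambda\le v'<v-\Lambda$.

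Call $y\in Y$ \emph{available} if it ends a string $T^{-o}y,\ldots,y$ whose first entrance $h(y)$ is free and is not the current exit. Then $o<\Lambda$. All but $O(B)$ elements of $Y^\circ$ are available. Indeed, $O(B)$ of them have been visited. From any other one we can go backwards along revealed edges. By Lemma \ref{struct}(b), within $\Lambda$ steps we reach a free entrance or the last state of an earlier walk. The latter case, and the case where the entrance is the current exit, concern $O(\Lambda)$ elements.

Let $y$ be available. With conditional probability $1-O(\Lambda W\eps)\ge1-\eta$, the next $v-v'-o-1$ draws are regular and fall at distance more than $2$ from $h(y)$. Regular draws preserve sparsity. So by Lemma \ref{struct}(a) each of them advances the walk by one state, and $h(y)$ remains free. The walk is then at a free exit in the phase preceding that of $T^{-o}y$. The following draw is $h(y)$ with probability at least $1/n$, and in that case $J(t)=y$. Summing over $y$, the conditional probability that $J(t)\in Y$ is at least $(1-\eta)|Y^\circ|/n-O(B/n)$.

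Now split $S\cap[3\Lambda,B)$ into residue classes modulo $3\Lambda$. Within a class, the outcome for each $t$ is known before the moment attached to the next one. By Azuma's inequality, the number of successes in a class is at least the sum of their conditional probabilities minus $\sqrt{2BH}$, except with probability $e^{-H}$. Adding over the classes gives \eqref{sample}.
\end{proof}

A cycle type is \emph{tame} if it has at most $R$ long parts and its short parts add up to at most $\eps n$. Suppose that $\sigma$ has a tame type. Choose in each cycle as many disjoint arcs of length $E$ as possible, and call them \emph{cells}. There are at most $2/\eps$ cells, and they miss at most $(R+1)\eps n$ states of each phase. To a missed state we assign the symbol $*$ in place of a cell. Let $\mu$ be the law of the cell of a uniform state. It is the same if the phase is prescribed.

\begin{propo}\label{equi}
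Let $\phi$ be good, with $\sigma$ of tame type. Let $J,J'$ be disjoint arcs of length $B$ starting at $z,z'$, and let $t$ be uniform in $[0,B)$. Then the joint law of the cells of
\[
\xi_j(\sigma^tz),\quad\xi_j(\sigma^tz')\qquad(2\le j\le m)
\]
is within total variation distance $O(\eta)$ of $\mu^{\otimes2(m-1)}$.
\end{propo}

\begin{proof}
Probabilities in this proof refer to auxiliary uniform choices, with $\phi$ fixed. We will sum errors $O(H^3B^{-1/2})$ over at most $(2/\eps)^{2m}$ tuples of cells, for a total of $O(\eta)$.

First let $x$ be uniform in $[n]$. Let $\mc A$ be the event that $\xi_1(x),\ldots,\xi_m(x)$ lie in $m$ different cells. By (G1), $\Prob(\mc A)=1-O(\eta)$. Take $2\le j\le m$ and different cells $I_1,\ldots,I_j$. Cut $I_j$ into arcs of length $B$, and apply (G2) to the target $Y=\{\xi_j(x):\xi_a(x)\in I_a\text{ for }a<j\}$. This gives
\[
\Prob(\xi_a(x)\in I_a,\ a\le j)\ge(1-\eta)\,\mu(I_j)\,\Prob(\mc A,\ \xi_a(x)\in I_a,\ a<j)-H^3B^{-1/2}.
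\]
The main terms on the right have total mass $1-O(\eta)$. They are dominated by the product of $\mu$ and the law of the first $j-1$ cells. So this product is within $O(\eta)$ of the law of the first $j$ cells. By induction, the cells of $\xi_1(x),\ldots,\xi_m(x)$ have a law within $O(\eta)$ of $\mu^{\otimes m}$.

Next let $x,x'$ be independent and uniform. Let $\mc A'$ be the event that the states $\xi_j(x),\xi_j(x')$ lie in $2m$ different cells, none of which meets $J\cup J'$. By the first step, $\Prob(\mc A')=1-O(\eta)$. Take different cells $I_2,\ldots,I_m,I'_2,\ldots,I'_m$ not meeting $J\cup J'$. Apply (G3) to $Y=\{\xi_1(x):\xi_a(x)\in I_a\text{ for }a\ge2\}$ and to the analogous $Y'$. The probability that the states of the proposition fall in these cells is at least
\[
(1-\eta)^2\,\Prob\big(\mc A',\ \xi_a(x)\in I_a,\ \xi_a(x')\in I'_a,\ a\ge2\big)-2H^3B^{-1/2}.
\]
We conclude in the same way.
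\end{proof}

\section{Words in random permutations}

\subsection{A key preliminary result}\label{seckey}
Let $P$ be the law of $\sigma$, and let $Q$ be the uniform law on the permutations with the sign of $w(c)$. Both are conjugation invariant. We write $P(\lambda)$ for the probability of a cycle type $\lambda$, and $P(\nu)$ for the probability that the \emph{short part} $(N_1,\ldots,N_b)$ equals $\nu$. We use the same notation for $Q$. The next result says that $\sigma$ is nearly uniform given its short part.

\begin{propo}\label{key}
There are numbers $\varrho(\nu)\ge0$, with $\sum_\nu\varrho(\nu)\le\exp(-n^{\gamma/200})$, such that every tame type $\lambda$ with the sign of $w(c)$ and short part $\nu$ satisfies
\[
|P(\lambda)-P(\nu)Q(\lambda\mid\nu)|\le\big(CP(\nu)/H+\varrho(\nu)\big)\,Q(\lambda\mid\nu).
\]
\end{propo}

\begin{proof}
Fix $\nu$. Let $\mc T$ be the set of tame types with this sign and short part, and put $f=P/Q$ on $\mc T$. A \emph{move} relates a type $\lambda\in\mc T$ having three long parts $M,l_1,l_2$, with $M\ge n/(4R)$, to the type $\lambda'\in\mc T$ in which they are merged into $M'=M+l_1+l_2$. We show that $f$ hardly changes under a move.

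\emph{Step 1: a bijection.} A \emph{merging configuration} consists of $\phi$ with $\sigma$ of type $\lambda$, three different cycles $\mc C_0,\mc C_1,\mc C_2$ of lengths $M,l_1,l_2$, points $x_1\in\mc C_1$, $x_2\in\mc C_2$, and points $y_1\ne y_2$ in $\mc C_0$. Perform the switchings at $\{x_1,y_1\}$ and $\{x_2,y_2\}$. By \eqref{switch}, $T$ becomes $T'=T\iota\rho$, where
\[
\rho=\prod_{a=1,2}\big(\xi_1(x_a)\ \xi_1(y_a)\big),\qquad \iota=\prod_{a=1,2}\ \prod_{j=2}^m\big(\xi_j(x_a)\ \xi_j(y_a)\big).
\]
All these transpositions are disjoint. Call the configuration \emph{idle} if $\iota$ is supported in $\mc C_0$ and the set $\mc C_0$ is still a single cycle of $T\iota$. Then $\rho$ merges the three cycles, the new permutation $\sigma'$ has type $\lambda'$, and $x_a=\sigma'^{\,l_a}(y_a)$.

A \emph{splitting configuration} consists of $\phi'$ with $\sigma'$ of type $\lambda'$, a cycle $\mc C$ of length $M'$, and $y_1,y_2\in\mc C$ such that the two sets $\{\sigma'^{\,t}(y_a):0\le t\le l_a\}$ are disjoint. There are $M'(M-1)$ such pairs in $\mc C$. Put $x_a=\sigma'^{\,l_a}(y_a)$ and define $\rho,\iota$ as above. Then $T'\rho$ cuts $\mc C$ into cycles $\mc C_0,\mc C_1,\mc C_2$ of lengths $M,l_1,l_2$. Call the configuration idle if $\iota$ is supported in $\mc C_0$ and this set is still a single cycle of $T'\rho\iota$.

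Since $T'\rho=T\iota$ and $T'\rho\iota=T$, the two switchings give a bijection between idle merging configurations and idle splitting configurations. For permutations of $[n]$, multiplication by $(x_1\,y_1)(x_2\,y_2)$ is likewise a bijection between \emph{all} the analogous configurations. The number of configurations per tuple, or per permutation, depends only on the type and is the same in both settings. Dividing one identity by the other gives
\begin{equation}\label{balance}
f(\lambda)\,\E[\theta_{\rm m}\mid\lambda]=f(\lambda')\,\E[\theta_{\rm s}\mid\lambda'],
\end{equation}
where $\theta_{\rm m}(\phi)$ and $\theta_{\rm s}(\phi')$ are the proportions of idle configurations.

\emph{Step 2: the proportions.} Multiply a cycle by $2(m-1)$ disjoint transpositions supported in it. Whether the product is a single cycle depends only on the cyclic order of their $4(m-1)$ points. Let $\kappa$ be the proportion of cyclic orders for which it is. Then $\kappa>0$: group the transpositions two by two, place the groups in disjoint intervals, and interlace the two transpositions of each group. In each group, one transposition splits the cycle and the other restores it. Put
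\[
\theta=\kappa(M/n)^{4(m-1)}\ge H^{-2m+2}/C .
\]
Up to $O(1/M)$, this would be the probability of idleness if the $4(m-1)$ states moved by $\iota$ were independent and uniform among all states. We claim that for good tuples
\begin{equation}\label{prop}
\theta_{\rm m}=\theta+O(\eta),\qquad\theta_{\rm s}=\theta+O(R\eta).
\end{equation}

A uniform point of a long cycle can be written $\sigma^t(z)$, with $z$ uniform in the cycle and $t$ independent and uniform in $[0,B)$.

For merging, choose $x_1,x_2,y_1,y_2$ independently in this way. Proposition \ref{equi}, applied to each point, shows that the cells of the states moved by $\iota$ have a law within $O(\eta)$ of $\mu^{\otimes4(m-1)}$. With probability $1-O(\eta)$ these cells are different and none is $*$. They then determine idleness, by the same rule as for independent uniform states. This proves the first estimate.

For splitting, choose $y_a=\sigma'^{\,t_a}(z_a)$ independently in $\mc C$, and condition on $z_1,z_2$. The arcs of length $B$ starting at $z_a$ and at $\sigma'^{\,l_a}(z_a)$ are disjoint. Proposition \ref{equi}, applied for $a=1$ and $a=2$, gives the same conclusion about the cells. Outside a set of pairs $(z_1,z_2)$ of probability $O(B/M')$, the disjointness condition on $y_1,y_2$ does not depend on $t_1,t_2$. Suppose that it holds. Except on the $O(1)$ cells meeting the four arcs, the set $\mc C_0$ and its cyclic order do not depend on $t_1,t_2$ either. So the conditional probability of idleness is $\theta+O(\eta)$. The disjointness condition has probability $(M-1)/M'\ge1/(5R)$, and \eqref{prop} follows.

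\emph{Step 3: chaining the moves.} Let $\mc B$ be the event that $\phi$ is not good. We have $R\eta/\theta=O(H^{-24})$. Also $Q(\lambda\mid\nu)\ge n^{-R}$ on $\mc T$. Indeed, a type with $r_l$ parts of length $l$, and at most $R$ parts in all, has uniform probability $\prod_l(l^{r_l}r_l!)^{-1}\ge n^{-R}$, and we apply this to the long parts. Thus \eqref{balance} and \eqref{prop} give
\[
|f(\lambda)-f(\lambda')|\le H^{-20}\big(f(\lambda)+f(\lambda')\big)+2\theta^{-1}n^R\,\Prob(\mc B,\nu)/Q(\nu).
\]

Any two elements of $\mc T$ are joined by at most $2R$ moves. The parity of the number of long parts is constant on $\mc T$, and the largest part is at least $n/(2R)$. Merge the other long parts into it, two at a time, until one or two long parts remain. If one remains, the type is determined. If there remain $M\ge l$, split two parts $b+1$ off $M$, then merge back $l$ and one of them. The resulting type is again determined. Hence, for all $\lambda,\lambda'\in\mc T$,
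\[
f(\lambda)=\big(1+O(1/H)\big)f(\lambda')+O\big(n^{R+1}\Prob(\mc B,\nu)/Q(\nu)\big).
\]
Averaging over $\lambda'$ under $Q(\cdot\mid\mc T)$ replaces $f(\lambda')$ by $P(\mc T)/Q(\mc T)$.

Under $Q(\cdot\mid\nu)$, the long cycles form a uniform permutation of $n'\le n$ points, conditioned on an event of probability at least $n^{-2}$. (The event contains a type with one or two parts.) The mean of $2^{\#\text{cycles}}$ on $\Sy_{n'}$ is $n'+1$, so
\begin{equation}\label{Qtame}
Q(\mc T\mid\nu)\ge1-2n^32^{-R}.
\end{equation}
The proposition follows with
\[
\varrho(\nu)=Cn^{R+1}\,\Prob(\mc B,\nu)+C\,\Prob(\nu,\text{ more than $R$ long cycles}).
\]
The sum of these numbers is bounded by Lemma \ref{good} and by Lemma \ref{few} with $\gamma'=\gamma/3$.
\end{proof}

\subsection{Case where the letters are uniform}

\begin{Th}\label{thU}
Let $w\in F_k$ be neither trivial nor a proper power. There is $\beta>0$ with the following property. Fix signs $\varepsilon_1,\ldots,\varepsilon_k$, let the $s_i$ be independent and uniform among the permutations of sign $\varepsilon_i$, and put $\sigma_n=w(s_1,\ldots,s_k)$. Then, uniformly over the permutations $\pi$ of sign $w(\varepsilon_1,\ldots,\varepsilon_k)$ with at most $n^\beta$ cycles,
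\[
\Prob(\sigma_n=\pi)=\frac2{n!}\big(1+O(n^{-\beta})\big).
\]
In particular, $\sigma_n$ is within total variation distance $O(n^{-\beta})$ of the uniform law on the permutations of that sign.
\end{Th}

The statements of the introduction for uniform letters follow by averaging over the signs. For the proof we need the law of the short part, with a relative error.

\begin{lem}\label{shortU}
In the setting of the theorem, there is $\beta_0>0$ such that, for all $b\le n^{\beta_0}$ and all $\nu$ with $\sum_l\nu_l\le n^{\beta_0}$,
\[
\Prob\big(N_l(\sigma_n)=\nu_l,\ l\le b\big)=\big(1+O(n^{-1/4})\big)\prod_{l\le b}e^{-1/l}\frac{l^{-\nu_l}}{\nu_l!}.
\]
\end{lem}

\begin{proof}
We may assume that $w$ is cyclically reduced. Let $\sum_{l\le b}r_l\le3n^{\beta_0}$. Let $G$ be the disjoint union, over $l\le b$, of $r_l$ circles spelling $w^l$. It has $p=O(n^{2\beta_0})$ vertices.

Consider the quotients of $G$ in which edges of the same color with a common origin or a common end are identified, and in which two vertices at the same position in $w$ are never identified. A quotient with $v$ vertices and $e_i$ edges of color $i$ has on average $(n)_v/\prod_i(n)_{e_i}$ embeddings in the graph of $(s_1,\ldots,s_k)$. The signs play no role, since $e_i\le n-2$. The sum of these numbers over the quotients is $\E\prod_ll^{r_l}(N_l)_{r_l}$. The graph $G$ itself contributes $1+O(p^2/n)$.

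Take a quotient and put $j=\sum_ie_i-v$. All its degrees are at least $2$, so $j\ge0$ and at most $2j$ vertices have larger degree. A component without such a vertex is a circle. It is the injective image of one circle of $G$, because $w$ is neither a proper power nor conjugate to its inverse. In particular $j\ge1$ for a proper quotient. Each vertex has at most $|w|$ preimages, so $u\le2j|w|$ circles of $G$ map to the other components.

Run through these $u$ circles. Record a pair of identified vertices whenever a circle begins at a vertex already seen, or a new edge ends at a vertex already seen. This makes $j+u$ records, and they force all other identifications. So there are at most $p^{2(1+2|w|)j}$ quotients with this $j$, and each contributes at most $2n^{-j}$. For $\beta_0$ small we obtain
\[
\E\prod_{l\le b}(N_l)_{r_l}=\big(1+O(n^{-1/2})\big)\prod_{l\le b}l^{-r_l}.
\]

By the Bonferroni inequalities, the required probability lies between consecutive partial sums, ordered by $\sum_la_l$, of
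\[
\sum_a(-1)^{\sum_l a_l}\ \E\prod_{l\le b}\frac{(N_l)_{\nu_l+a_l}}{\nu_l!\,a_l!}.
\]
Truncate at order $\lfloor n^{\beta_0}\rfloor$ and put $h=\sum_{l\le b}1/l$. The result is $\big(e^{-h}+O(n^{-1/2}e^h)\big)\prod_ll^{-\nu_l}/\nu_l!$. Since $e^{2h}=O(b^2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thU}]
If $w$ is conjugate to some $g_i^{\pm1}$, there is nothing to prove. Otherwise we may assume that $w$ is mixed. Take $\delta=1/2$.

We have $\Prob(N_j(s_i)\ge r)\le2/r!$. So, except with probability $e^{-\sqrt n}$, no $D_i$ contains an integer $a$ with $0<|a|\le2|w|$. The tuple is then $\delta$-generic. Condition (H0) is clear, and (H1) holds because $w$ is not a proper power. For (H2), the map $q\mapsto h-q$ either fixes an index, which would force $\alpha_q=0$, or exchanges two consecutive indices, which would force $i_q=i_{q+1}$.

Choose $\gamma$ so small that Lemma \ref{shortU} applies to $b$, both for $w$ and for the word $g_1$. Put $\beta=\gamma/400$. Let $\lambda$ be a type of the right sign with at most $n^\beta$ parts, and let $\nu$ be its short part. Then $\lambda$ is tame and $Q(\nu)\ge Q(\lambda)\ge n^{-n^\beta}$.

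Apply Proposition \ref{key} conditionally on the cycle types of the $s_i$, and average. With $P$ now denoting the law of $\sigma_n$, we get
\[
P(\lambda)=Q(\lambda\mid\nu)\Big(\big(1+O(1/H)\big)P(\nu)+O\big(e^{-n^{2\beta}}\big)\Big)+O\big(e^{-\sqrt n}\big).
\]
Lemma \ref{shortU} gives $P(\nu)=(1+O(n^{-1/4}))Q(\nu)$. Hence $P(\lambda)=(1+O(n^{-\beta}))Q(\lambda)$, and the local estimate follows by conjugation invariance. Finally, the permutations with more than $n^\beta$ cycles have $Q$-probability at most $2(n+1)2^{-n^\beta}$, which gives the bound in total variation.
\end{proof}

\begin{cor}\label{image}
Let $w$ be neither trivial nor a proper power. There is $C_w$ such that, for every $n$, each even permutation of $[n]$ with no cycle shorter than $C_w$ is a value of $w$, and each permutation of $[n]$ agrees with a value of $w$ outside at most $C_w$ points.
\end{cor}

\begin{proof}
By Theorem \ref{thU}, there is $n_0$ such that every even permutation of at least $n_0$ points with at most two cycles is a value of $w$. Values on disjoint sets can be juxtaposed. So we can realize the cycles longer than $n_0$, taking those of odd length singly and those of even length in pairs. This proves the first claim. If one cycle of even length is left over, we shorten it by one point.

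For each $l\le n_0$, the word $w$ takes a value of order $l$ in some finite group. Indeed, under the Magnus embedding $g_i\mapsto1+X_i$, write $w=1+aF+\cdots$, where $a\ge1$ and $F$ is homogeneous of lowest degree with coprime integer coefficients. Reduce modulo $al$ and modulo the terms of higher degree. The regular representation of the resulting group gives a value of $w$ made of $l$-cycles only. Copies of it realize all but boundedly many $l$-cycles. On the remaining points we use the identity.
\end{proof}

\subsection{Case where the letters are uniform in conjugacy classes}
Recall that $\sigma_n^{[l]}$ is uniform among the permutations with the same sign and the same $N_1,\ldots,N_l$ as $\sigma_n$.

\begin{Th}\label{thC}
Let $w$ be mixed and $0<\delta\le1/2$. There are $l_0\ge0$ and $\beta>0$, depending only on $w$ and $\delta$, with the following property. Let $c$ be $\delta$-generic for $w$, let the $s_i$ be independent and uniform in the conjugacy classes of the $c_i$, and put $\sigma_n=w(s_1,\ldots,s_k)$. Then
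\[
\dtv\big(\sigma_n,\sigma_n^{[l_0]}\big)=O(n^{-\beta}).
\]
If moreover $\fix(c_{i_q}^{\alpha_q})\le n^{1/2-\delta}$ for all $q$, this holds with $l_0=0$. In all cases the ranked cycle lengths of $\sigma_n$, divided by $n$, converge in law to $\mathrm{PD}(1)$.
\end{Th}

We return to the notation of Section \ref{seckey}. Let $\mathbf e_l$ be the $l$th unit vector.

\begin{lem}\label{shortC}
The short cycles cover at most $\eps n$ points, except with probability $O(n^{-\delta/2})$. Moreover, there is $l_0=l_0(w,\delta)$ such that, for $l_0<l\le b$,
\begin{equation}\label{stein}
\sum_\nu\big|l(\nu_l+1)P(\nu+\mathbf e_l)-P(\nu)\big|=O(n^{-\delta/2}).
\end{equation}
Under the additional assumption of the theorem, this holds with $l_0=0$.
\end{lem}

\begin{proof}
We use explorations of $O(b)$ steps with one or two starts. We now allow walks to revisit states, and we allow further walks to begin at states $\xi_j(x)$ once $e(x)$ is revealed. The bound \eqref{draw} remains valid, and every port met is within distance $O(b)$ of a drawn port.

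Call two draws \emph{close} if their ports are within distance $b^2$. The classes of the equivalence relation generated by closeness are called \emph{sites}. Every port met is attached to a unique site, and the two ports of a visited state are attached to the same one. Let $G$ be the multigraph whose vertices are the sites and whose edges are the revealed edges. It is a forest if there is no close pair, and it has at most one circuit if there is one close pair.

A trajectory of $T$ traces a walk in $G$, which can backtrack only at a defective site. Suppose that no site is defective and that $G$ has exactly one circuit. Every explored cycle of $T$ then winds around this circuit. By Lemma \ref{sep}, there is at most one such cycle, and it winds exactly once.

By \eqref{draw}, a close pair or a defective draw occurs with probability $O(b^4n^{-\delta})$. This bounds the probability that a uniform point lies in a short cycle, and Markov's inequality gives the first assertion.

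Call $(\phi,x,y)$ a \emph{transition} if $x$ lies in an $l$-cycle, and if after the switching at $\{x,y\}$ we have $x=\sigma'^{\,l}(y)$ and the short part has decreased by exactly $\mathbf e_l$. Let $t(\nu)$ be the expected number of transitions whose final short part is $\nu$. Counting before and after the switching gives
\begin{equation}\label{two}
t(\nu)\le n\,l(\nu_l+1)P(\nu+\mathbf e_l),\qquad t(\nu)\le n\,P(\nu).
\end{equation}
It suffices to show that, in each inequality, the differences add up to $O(b^8n^{1-\delta})$.

In both cases we explore $b+1$ periods from each of the $2m$ states $\xi_j(x),\xi_j(y)$. By \eqref{switch}, only the cycles through these states are affected by the switching. A short cycle through one of them, before or after the switching, is made of explored pieces. So it is a closed walk in $G$ or in the switched graph.

\emph{The second inequality.} Take $y$ uniform, explore up to $x=\sigma^l(y)$, and then explore from the $2m$ states. Except with probability $O(b^4n^{-\delta})$, the graph $G$ is a tree without defective sites. Then no affected cycle is short. The switching closes the path from $y$ to $x$ into an $l$-cycle containing $x$, and creates exactly one circuit. So this is the only short affected cycle after the switching, and the switched triple is a transition.

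\emph{The first inequality.} Take $x,y$ independent and uniform. We must show that the event that $x$ lies in an $l$-cycle, but $(\phi,x,y)$ is not a transition, has probability $O(b^8n^{-1-\delta})$. By \eqref{draw}, this bound holds for the probability of having two close pairs, or a close pair and a defective draw, or at least $3/\delta$ defective draws. Two cases remain.

Suppose that there is one close pair and no defective draw. The cycle of $x$ then winds once around the unique circuit, and $e(y)$ lies in another component, which is a tree. This cycle is the only short affected cycle. The switched graph is a tree, so no affected cycle is short afterwards. Also $x=\sigma'^{\,l}(y)$ by \eqref{switch}. Thus we have a transition.

Suppose that there is no close pair and that there are fewer than $3/\delta$ defective draws. The cycle of $x$ traces a subtree whose leaves are defective. This subtree has $O(1)$ leaves, branch points and defective sites. They are joined by $O(1)$ paths of nondefective sites of degree $2$. The cycle runs through each path in both directions, so each has fewer than $2L$ sites by Lemma \ref{sep}(b). Each edge is crossed at most $2L$ times. Hence $l$ is at most a constant $l_0$, and this case does not occur for $l>l_0$.

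Finally, the subtree has at least two leaves, and the port drawn at a leaf is fixed by some $c_{i_q}^{\alpha_q}$. Under the additional assumption, this has probability $O(b^2n^{-1-2\delta})$. So the last case is negligible for every $l\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Choose $\gamma$ so small that Lemma \ref{shortU} applies to $b$ for the word $g_1$ on any $n'\ge n/2$ points. Let $P^*=\sum_\nu P(\nu)Q(\cdot\mid\nu)$. By Lemma \ref{shortC} and \eqref{Qtame}, the tame types have $P^*$-probability $1-O(1/H)$. Summing Proposition \ref{key} over them gives $\dtv(P,P^*)=O(1/H)$.

The law of $\sigma_n^{[l_0]}$, given the short part $\nu$, is also $Q(\cdot\mid\nu)$. So it remains to compare the laws of the short parts of $\sigma_n$ and $\sigma_n^{[l_0]}$. We show that both are within $O(n^{-\delta/4})$ of
\begin{equation}\label{product}
\mathrm{Law}\big(N_1(\sigma_n),\ldots,N_{l_0}(\sigma_n)\big)\otimes\bigotimes_{l_0<l\le b}\Poiss(1/l).
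\end{equation}

For any summable sequence $(p_j)_{j\ge0}$, induction on $j$ gives
\[
\sum_j\big|p_j-p_0l^{-j}/j!\big|\le e\sum_j\big|l(j+1)p_{j+1}-p_j\big| .
\]
So by \eqref{stein}, replacing $N_l(\sigma_n)$ by an independent $\Poiss(1/l)$ variable changes the law of the short part by $O(n^{-\delta/2})$. These replacements are contractions for the total variation distance. Performing them for all $l\in(l_0,b]$ costs $O(bn^{-\delta/2})$ and yields \eqref{product}.

For $\sigma_n^{[l_0]}$, condition on $N_1,\ldots,N_{l_0}$. By Lemma \ref{shortC} we may assume that the cycles they count cover at most $\eps n$ points. The other cycles form a uniform permutation of given sign on $n'\ge n/2$ points, conditioned to have no cycle of length at most $l_0$. By Lemma \ref{shortU} for the word $g_1$, before this conditioning the short part is within $O(n^{-1/4})$ of independent Poisson variables. The conditioning event therefore has probability bounded below, and we again obtain \eqref{product}. This proves the estimate in total variation.

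For the last assertion, it suffices to consider this conditioned permutation. Let $q^\pm_u$ be the probability that a uniform element of $\Sy_u$ has sign $\pm$ and no cycle of length at most $l_0$. By Lemma \ref{shortU}, $q_u^+$ and $q_u^-$ have the same positive limit. On $u$ points, the cycle of a given point has length $j>l_0$ with probability $q^{\pm'}_{u-j}/(uq_u^\pm)$, for the appropriate sign $\pm'$. The remaining cycles then have a law of the same form. So the size-biased cycle lengths, divided by $n$, converge to uniform stick-breaking, whose ranked version is $\mathrm{PD}(1)$ \cite{ABT}.
\end{proof}

\subsection{Case of restricted cycle lengths}\label{secA}
Let $A_1,\ldots,A_k$ be arbitrary nonempty sets of positive integers, and put $d_i=\sup A_i$. Let $\Gamma$ be the quotient of $F_k$ by the relations $g_i^{d_i}=1$ for the finite $d_i$. By convention, $\infty$ divides only $0$. We let $n$ tend to infinity through the integers for which every $\Sy_n(A_i)$ is nonempty.

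\begin{Th}\label{thA}
Let $w$ be mixed, with $d_{i_q}\nmid\alpha_q$ for all $q$. Suppose that in $\Gamma$ it is neither a proper power nor conjugate to its inverse. Let the $s_i$ be independent and uniform in $\Sy_n(A_i)$, and put $\sigma_n=w(s_1,\ldots,s_k)$. Then there are $l_0\ge0$ and $\beta>0$ such that
\[
\dtv\big(\sigma_n,\sigma_n^{[l_0]}\big)=O(n^{-\beta}),
\]
and the ranked cycle lengths of $\sigma_n$, divided by $n$, converge in law to $\mathrm{PD}(1)$. If each $A_i$ is infinite or a singleton, one can take $l_0=0$.
\end{Th}

When all $A_i$ are infinite, the assumptions say only that the mixed word $w$ is not a proper power. For $w=g_1\cdots g_k$ with $k\ge2$ and all $d_i\ge2$, they exclude only the product of two involutions, which is the exceptional case found in \cite{BG}.

\begin{proof}
Let $j<j'$ belong to $A_i$, and write $N_j=N_j(s_i)$. Counting ordered families of marked cycles gives
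\[
j^{j'}\,\E(N_j)_{j'}=(n)_{jj'}\,\frac{|\Sy_{n-jj'}(A_i)|}{|\Sy_n(A_i)|}=j'^{\,j}\,\E(N_{j'})_j\le n^j .
\]
So for every $a>0$ we have $N_j\le n^{j/j'+a}$, except with probability $O(n^{-a})$.

If $d_i\nmid\alpha$, the fixed points of $s_i^\alpha$ lie in cycles of lengths $j\mid\alpha$ with $j<d_i$. Hence there is $\delta\in(0,1/4]$ such that, except with polynomially small probability, every element of $D_i\cap[-2|w|,2|w|]$ is divisible by $d_i$, for each $i$. The tuple $(s_1,\ldots,s_k)$ is then $\delta$-generic. Condition (H0) holds by assumption. A failure of (H1) would make $w$ a proper power in $\Gamma$, and a failure of (H2) would make it conjugate to its inverse.

If $A_{i_q}$ is a singleton, then $\fix(s_{i_q}^{\alpha_q})=0$. If it is infinite, we may take $j'>10j$ above, and get $\fix(s_{i_q}^{\alpha_q})\le n^{1/4}\le n^{1/2-\delta}$ except with polynomially small probability. The theorem now follows by applying Theorem \ref{thC} conditionally on the cycle types of the $s_i$.
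\end{proof}

\end{document}
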